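\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}
\title{Diophantine tuples over finite fields\\ through Lie algebra homology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Diophantine tuple over $\F_q$ is a set of non-zero elements such that the product of any two, increased by one, is a square. Weil's bound shows that the number of such tuples of size $k$ agrees with the random model for $k$ up to about $\frac12\log_2 q$. We prove that the agreement persists up to $(1-o(1))\log_2 q$, and that this range is best possible when $q$ is a square. This improves the known lower bounds on the size of the largest Diophantine tuple. We also show that the pattern of squares among the values $x_ax_b+1$, for $k$ random elements, is close to uniform up to the optimal threshold $k=(2-o(1))\log_2 q$.

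The proofs rest on a bound for the number of rank one local systems on a hyperplane arrangement that have cohomology in low degree. We obtain it by reducing modulo $2$ and interpreting the resulting complex as the homology of a Lie algebra.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $q$ be an odd prime power and let $\lambda\in\F_q^*$. A \emph{$D(\lambda)$-tuple} of size $k$ is a set $\{x_1,\dots,x_k\}$ of $k$ non-zero elements of $\F_q$ such that $x_ax_b+\lambda$ is a square, possibly zero, whenever $a\ne b$. For $\lambda=1$ these are the Diophantine tuples, the finite field version of Fermat's set $\{1,3,8,120\}$. We write $N_k(q,\lambda)$ for their number and $M(q,\lambda)$ for the largest possible size. All logarithms are to base $2$.

If the $\binom k2$ conditions behaved like independent coin tosses, we would have
\begin{equation}\label{eq:model}
 N_k(q,\lambda)\sim \frac{q^k}{k!\,2^{\binom k2}} .
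\end{equation}
For fixed $k$ this is known: see Dujella and Kazalicki \cite{DK}, and Shparlinski \cite{Sh} for a sharper error term. The problem we study is how large $k$ can be in terms of $q$.

The classical approach, which goes back to work on Paley tournaments and graphs \cite{GS,BT}, chooses one element at a time and applies Weil's bound. After $k$ steps there are $q/2^k+O(k\sqrt q)$ candidates for the next element, so the method stops near $k=\frac12\log q$. Kim, Yip and Yoo \cite{KYY2} obtained larger tuples from the quasi-randomness of the associated graph. Table~\ref{tab:bounds} lists the lower bounds known to us.

\begin{table}[htbp]
\centering
\begin{tabular}{|c|c|c|}
\hline
Lower bound on $M(q,1)$ & Source & Method\\
\hline
$(\frac12-o(1))\log q$, $q$ prime & Dujella--Kazalicki \cite{DK} & Weil's bound\\
$(\frac12-o(1))\log q$ & Kim--Yip--Yoo \cite{KYY1} & explicit construction\\
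about $0.63\log q$ & Kim--Yip--Yoo \cite{KYY2} & quasi-randomness\\
$(1-o(1))\log q$ & Theorem \ref{th:tuples} & cohomology in $k$ variables\\
\hline
\end{tabular}
\caption{Lower bounds on the size of the largest Diophantine tuple}
\label{tab:bounds}
\end{table}

Our main result is Theorem \ref{th:tuples}, which we state here together with its converse, Proposition \ref{pr:sharp}.

\begin{theorem*}
Fix $\delta\in(0,1)$. As $q\to\infty$, the formula \eqref{eq:model} holds uniformly for $\lambda\in\F_q^*$ and $k\le(1-\delta)\log q$. In particular
\[
 M(q,\lambda)\ge(1-o(1))\log q .
\]
If $q$ is a square and $\lambda=1$, then \eqref{eq:model} fails for $k=\lceil\log q\rceil+2$.
\end{theorem*}

Thus $\log q$ is, to leading order, the exact range in which \eqref{eq:model} is valid for all odd $q$. We do not determine the order of growth of $M(q,\lambda)$ for prime $q$.

The proof treats all patterns of squares and non-squares at once. For almost all patterns, it reaches twice as far (Theorem \ref{th:patterns} and Proposition \ref{pr:sharp}).

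\begin{theorem*}
Choose $x_1,\dots,x_k\in\F_q$ at random and join $a$ to $b$ when $x_ax_b+\lambda$ is a square. The total variation distance between this graph and a uniformly random graph tends to $0$ if $k\le(2-\delta)\log q$, and tends to $1$ if $k\ge 2\log q+2$. The same holds with $x_a+x_b$ in place of $x_ax_b+\lambda$.
\end{theorem*}

Both results come from estimating one character sum in $k$ variables for each graph $H$ on $k$ vertices. By Deligne's theorem, this sum saves a factor of about $q^{\ell/2}$ if a certain local system has no cohomology below degree $\ell$. Our local systems have order two, so the usual non-resonance conditions for vanishing are not satisfied. Following Papadima and Suciu \cite{PS}, we bound their cohomology by that of an explicit complex over $\F_2$. Writing $\ell(H)$ for the first degree in which this complex has cohomology, we prove the following as Theorem \ref{th:count}.

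\begin{theorem*}
For $\varepsilon>0$, $k\ge k_0(\varepsilon)$ and $i\ge1$, at most $2^{(1+\varepsilon)ik/2}$ graphs $H$ on $\{1,\dots,k\}$ satisfy $\ell(H)\le i$.
\end{theorem*}

Section \ref{se:complex} is devoted to this theorem. Its main step, Proposition \ref{pr:local}, bounds $\ell(H)$ in terms of finitely many small, overlapping induced subgraphs of $H$. The arithmetic consequences are drawn in Section \ref{se:tuples} and their sharpness is discussed in Section \ref{se:sharp}. The passage to \'etale cohomology is in Appendix \ref{se:etale}.

\section{The complex of a graph}\label{se:complex}

This section uses only linear algebra over $\F_2$ and some probability. We write $[k]=\{1,\dots,k\}$.

\subsection{The Orlik--Solomon algebra}\label{ss:OS}

Fix $C=\{0,1,-1\}$ or $C=\{0\}$. These two choices will correspond to $xy+\lambda$ and $x+y$. For a finite set $S$ of \emph{vertices}, consider the following affine hyperplanes, over a field of characteristic different from $2$:
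\begin{equation}\label{eq:arr}
 u_a=c\quad(a\in S,\ c\in C),\qquad u_a=\pm u_b\quad(a,b\in S,\ a\ne b).
\end{equation}
Let $A(S)$ be the Orlik--Solomon algebra of this arrangement over $\F_2$. It is commutative and graded, with one generator $[u_a-c]$ or $[u_a\pm u_b]$ of degree one for each hyperplane. Generators have square zero. A product $g_1\cdots g_m$ is zero if the hyperplanes have empty intersection, and $\sum_j\prod_{i\neq j}g_i=0$ if they meet and are dependent. We put $e_{ab}=[u_a+u_b]$.

A \emph{flat}, that is, a non-empty intersection of hyperplanes, determines a set $Z\subseteq S$ of \emph{pinned} vertices whose coordinates are constant on it. It also determines a partition of $S\setminus Z$ into \emph{blocks}, within which the coordinates agree up to sign. Its codimension is $|Z|+\sum_I(|I|-1)$, where $I$ runs over the blocks. In particular,
\begin{equation}\label{eq:half}
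 \text{codimension}\ \ge\ \tfrac12\,\#\{\text{vertices that do not form a block by themselves}\}.
\end{equation}

We use two standard facts \cite[Chapters 3 and 5]{OT}.
\begin{enumerate}
\item[(A1)] $A(S)=\bigoplus_Y A_Y$, where $Y$ runs over the flats and $A_Y$ is spanned by the products of independent hyperplanes with intersection $Y$. It lies in degree $\operatorname{codim}Y$, and it is the tensor product of the corresponding spaces for the pinned set and the blocks.
\item[(A2)] For $y\in S$, the algebra $A(S)$ is a free $A(S\setminus\{y\})$-module, with basis $1$ and the generators that involve $y$.
\end{enumerate}
The second fact holds because the arrangement is of fibre type: on the complement of the arrangement for $S\setminus\{y\}$, the forbidden values $c$ and $\pm u_z$ of $u_y$ are distinct. Consequently, any total order on $S$ gives a basis of \emph{standard monomials}. In such a monomial each vertex $y$ contributes at most one factor, its \emph{link}, which is either $[u_y-c]$ or $[u_y\pm u_z]$ with $z<y$.

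\begin{definition}
For a graph $H$ on $S$, put
\[
 \omega_H=\sum_{ab\in H}\bigl(e_{ab}+[u_a-1]+[u_b-1]\bigr)\ \text{ if }C=\{0,1,-1\},\qquad
 \omega_H=\sum_{ab\in H}e_{ab}\ \text{ if }C=\{0\}.
\]
Since $\omega_H^2=0$, multiplication by $\omega_H$ makes $A(S)$ a complex. Let $\beta_i(H)$ be the dimension of its cohomology in degree $i$, and let $\ell(H)$ be the least $i$ with $\beta_i(H)\ne0$, or $\infty$ if there is none.
\end{definition}

Note that $\ell(H)=0$ only if $H$ has no edges. We will repeatedly use that if a finitely filtered complex has cohomology in degree $i$, then so does one of its graded pieces.

Let $B(S)$ be the quotient of $A(S)$ by the ideal generated by the $[u_a-c]$. This ideal is the sum of the $A_Y$ with a pinned vertex, and it is spanned by the standard monomials containing some $[u_a-c]$. So (A2) holds for $B(S)$, with basis $1$ and the $[u_y\pm u_z]$. Writing $L(I)=B^{|I|-1}(I)$ for the top degree part of $B(I)$, we get
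\begin{equation}\label{eq:blocks}
 B(S)=\bigoplus_{\pi\text{ a partition of }S}\ \bigotimes_{I\in\pi}L(I).
\end{equation}
The image of $\omega_H$ in $B(S)$ is $\sum_{ab\in H}e_{ab}$.

\subsection{A first vanishing result}

The following crude bound will be enough when $\ell(H)$ is small compared with the number of vertices.

\begin{lemma}\label{le:crude}
A graph $H$ has at most $6\ell(H)$ non-isolated vertices.
\end{lemma}

\begin{proof}
Take a maximal matching, with $s$ edges, and let $T$ be the set of non-isolated vertices that it misses. Then $T$ is an independent set. It suffices to show that $s\le2\ell(H)$ and $|T|\le2\ell(H)$.

For the first inequality, attach to each flat the set $\Gamma$ of matching edges that are unions of blocks. The differential can only shrink $\Gamma$, so this defines a filtration. The graded piece for $\Gamma$ is the tensor product of the complexes $B(\{a,b\})$, for $ab\in\Gamma$, and a complex on the remaining vertices. Each $B(\{a,b\})$ has cohomology only in degree $1$. Every matching edge outside $\Gamma$ has an endpoint that is not a block by itself, so by \eqref{eq:half} the last factor lies in degrees at least $(s-|\Gamma|)/2$. Hence $\ell(H)\ge s/2$.

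For the second inequality, filter by the number of blocks that are not of the form $\{y\}$ with $y\in T$. As $T$ is independent, the differential does not increase this number. The graded differential is $\sum_{y\in T}\partial_y$. Here $\partial_y$ is zero unless $\{y\}$ is a block, and otherwise multiplies by the part $\omega_y$ of $\omega_H$ that involves $y$. The element $\omega_y$ is non-zero and involves no other vertex of $T$.

Order $S$ with $S\setminus T$ first. Call $y\in T$ \emph{loose} in a standard monomial if it occurs in no link of another vertex and its own link, if any, involves no other vertex of $T$. The graded differential changes neither the set of loose vertices nor the links of the other vertices. Once these data are fixed, the complex is a shift of a tensor product, over the loose $y$, of two-term complexes $1\mapsto\omega_y$. Each of these has cohomology only in degree $1$. So the cohomology lies in the degree in which every loose vertex has a link. In that degree no vertex of $T$ is a block by itself, and \eqref{eq:half} gives $\ell(H)\ge|T|/2$.
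\end{proof}

\subsection{The Lie algebra of blocks}

Fix a graph $H$ on $S$. For disjoint $T,R\subseteq S$, let
\[
 Q(T,R)=B(T\cup R)\big/B^{>0}(R)\,B(T\cup R),
\]
with the differential given by the induced graph $H[T\cup R]$. Ordering $R$ first, we see that $Q(T,R)$ is the part of \eqref{eq:blocks} in which the vertices of $R$ lie in distinct blocks. A partition with $N$ blocks disjoint from $R$ contributes in degree $|T|-N$.

\begin{definition}
For disjoint $W,R\subseteq S$, the \emph{defect} $d(W,R)$ is the largest $N$ such that $Q(T,R)$ has non-zero cohomology in degree $|T|-N$ for some $T\subseteq W$.
\end{definition}

The defect is non-negative, is non-decreasing in $W$, and depends only on $H[W\cup R]$.

\begin{proposition}\label{pr:local}
Let $R_1,\dots,R_w\subseteq S$ be disjoint, let $R$ be their union and let $V=S\setminus R$. Let $W_1,\dots,W_w$ be arbitrary subsets of $V$. Let $\nu$ be the largest number of disjoint non-empty subsets of $V$, none of which is contained in any $W_j$. Then
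\[
 \ell(H)\ \ge\ |V|-\nu-\sum_{j=1}^w d(W_j,R_j).
\]
\end{proposition}

The link between such complexes and Lie algebra homology goes back to Schechtman and Varchenko \cite{SV}. Tensoring resolutions that come from different quotients is a familiar device in modular representation theory; compare \cite{BC}. For the homological algebra we refer to \cite[Chapter 7]{We}.

\begin{proof}
\emph{Step 1: removing $R$ and the pinned vertices.}
Since $A(S)$ is free over $A(R)$, the ideals $A^{\ge j}(R)A(S)$ filter it with graded pieces $A^j(R)\otimes\bigl(A(S)/A^{>0}(R)A(S)\bigr)$. Filter the last factor by the pinned set $Z\subseteq V$. The graded pieces are sums of copies of $Q(V\setminus Z,R)$, shifted up by $|Z|$. Therefore
\begin{equation}\label{eq:step1}
 \ell(H)\ge|V|-d(V,R).
\end{equation}

\emph{Step 2: the Lie algebra.}
For disjoint $I,J\subseteq S$, let $\omega_{IJ}$ be the sum of the $e_{ab}$ over the edges of $H$ between $I$ and $J$. For $x\in L(I)$ and $y\in L(J)$, put
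\[
 [x,y]=\omega_{IJ}\,xy\in L(I\cup J)\quad\text{if }I\cap J=\emptyset,\qquad [x,y]=0\quad\text{otherwise}.
\]
This bracket is alternating. For pairwise disjoint $I,J,K$, the Jacobi identity follows from
\[
 \omega_{IJ}(\omega_{IK}+\omega_{JK})+\omega_{JK}(\omega_{IJ}+\omega_{IK})+\omega_{IK}(\omega_{IJ}+\omega_{JK})=0,
\]
and in all other cases its three terms vanish. So for $W\subseteq V$ and $z\in S\setminus W$ we obtain a Lie algebra and a module over it,
\[
 \g_W=\bigoplus_{\emptyset\ne I\subseteq W}L(I),\qquad M^W_z=\bigoplus_{I\subseteq W}L(I\cup\{z\}).
\]
We grade both by $\mathbb N^V$, placing the summand indexed by $I$ in the degree $\mathbf 1_I$. Degrees of this form are called \emph{squarefree}. For $R'\subseteq R$, put $M^W_{R'}=\bigotimes_{r\in R'}M^W_r$.

The differential of $Q(T,R')$ either merges two blocks disjoint from $R'$, which is the bracket, or merges such a block with the block of some $r\in R'$, which is the action. Thus $Q(T,R')$ is the part of degree $\mathbf 1_T$ of the Chevalley--Eilenberg complex $\bigwedge^\bullet\g_W\otimes M^W_{R'}$, and
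\begin{equation}\label{eq:CE}
 H^{|T|-N}\bigl(Q(T,R')\bigr)=H_N\bigl(\g_W,M^W_{R'}\bigr)_{\mathbf 1_T}\qquad(T\subseteq W).
\end{equation}

Write $\g=\g_V$. For an $\mathbb N^V$-graded $\g$-module $M$, let $\Delta(M)$ be the largest $N$ for which $H_N(\g,M)$ is non-zero in a squarefree degree, or $-\infty$ if there is none. By \eqref{eq:CE}, $d(V,R)=\Delta(M^V_R)$.

The components of $M$ in non-squarefree degrees form a submodule. Say that two modules are \emph{equivalent} if their quotients by these submodules are isomorphic. Equivalence preserves $\Delta$ and is compatible with tensor products. An upper bound on $\Delta$ is preserved by direct sums, extensions, and shifts of the grading by elements of $\mathbb N^V$. Finally, if $F_\bullet\to M$ is a resolution, then
\begin{equation}\label{eq:res}
 \Delta(M)\le\max_j\bigl(j+\Delta(F_j)\bigr).
\end{equation}

\emph{Step 3: simplifying the module.}
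Killing the $L(I)$ with $I\not\subseteq W$ defines a homomorphism $\g\to\g_W$, through which we regard $\g_W$-modules as $\g$-modules. We claim that for $r\in R$ and $W\subseteq V$, the module $M^V_r$ has a finite filtration whose quotients are equivalent to shifts of $M^W_r$.

First filter $M^V_r$ by $|I\setminus W|$. The graded pieces are sums of the $\g_W$-modules
\[
 E_J=\bigoplus_{I\subseteq W}L(I\cup J\cup\{r\}),\qquad J\subseteq V\setminus W.
\]
Give $L(J\cup\{r\})$ the degree $\mathbf 1_J$ and the trivial action, and consider the map
\[
 L(J\cup\{r\})\otimes\bigotimes_{z\in J}M^W_z\otimes M^W_r\longrightarrow E_J
\]
given by multiplication in squarefree degrees and by zero in the other degrees. It is $\g_W$-linear, because $\omega_{IK}$ is additive in $K$. It is bijective in squarefree degrees. Indeed, order $J\cup\{r\}$ before $W$. A standard monomial of $L(I\cup J\cup\{r\})$ is then a signed tree on $J\cup\{r\}$ together with a signed tree hanging from each of its vertices, and these hanging trees partition $I$.

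Now filter $L(J\cup\{r\})\otimes\bigotimes_{z\in J}M^W_z$ by total degree. The quotients are trivial modules, which proves the claim.

Applying the claim with $W=W_j$ to each $r\in R_j$ and taking tensor products, we get
\begin{equation}\label{eq:step3}
 d(V,R)\le\Delta(P),\qquad\text{where }P=\bigotimes_{j=1}^wM^{W_j}_{R_j}.
\end{equation}

\emph{Step 4: tensoring resolutions.}
Let $U_j$ be the enveloping algebra of $\g_{W_j}$. It is a connected graded algebra, so $M^{W_j}_{R_j}$ has a minimal graded free resolution, whose $N$th term is $U_j\otimes H_N(\g_{W_j},M^{W_j}_{R_j})$. By \eqref{eq:CE}, this term is zero in squarefree degrees when $N>d(W_j,R_j)$.

The tensor product of these $w$ resolutions over $\F_2$ is a resolution of $P$ by $\g$-modules. Its terms are direct sums of shifts of $U=U_1\otimes\dots\otimes U_w$, and those of index larger than $\sum_jd(W_j,R_j)$ are zero in squarefree degrees. So \eqref{eq:res} gives
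\begin{equation}\label{eq:step4}
 \Delta(P)\le\Delta(U)+\sum_jd(W_j,R_j).
\end{equation}

The kernel $\mathfrak k$ of $\g\to\prod_j\g_{W_j}$ is the sum of the $L(I)$ with $I$ not contained in any $W_j$. By the Poincar\'e--Birkhoff--Witt theorem, $U$ is a graded free module over the enveloping algebra $U(\g/\mathfrak k)$. By Shapiro's lemma,
\[
 H_N\bigl(\g,U(\g/\mathfrak k)\bigr)=H_N(\mathfrak k,\F_2).
\]
This is a subquotient of $\bigwedge^N\mathfrak k$, which vanishes in squarefree degrees for $N>\nu$. Hence $\Delta(U)\le\nu$. Combining this with \eqref{eq:step1}, \eqref{eq:step3} and \eqref{eq:step4} finishes the proof.
\end{proof}

\subsection{The defect of a random graph}

We next show that $d(W,R)$ is small if the edges from each vertex of $W$ to $R$ are hard to predict. No independence between edges is assumed.

\begin{lemma}\label{le:random}
Let $H$ be a random graph on $[n]$, with any distribution, and let $W,R\subseteq[n]$ be disjoint. For $y\in W$, let $h_y\in\F_2^R$ record the edges from $y$ to $R$. Let $\cG_y^*$ be the $\sigma$-algebra generated by $H-y$ and the edges from $y$ to $W$, and put
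\[
 p_y=\E\sum_{h\in\F_2^R}\Pr(h_y=h\mid\cG_y^*)^2 .
\]
Then for every $\theta\in(0,1)$,
\[
 \E\,d(W,R)\le\frac{n\log(4n+4)}{\log(1/\theta)}+\frac1\theta\sum_{y\in W}p_y .
\]
\end{lemma}

\begin{proof}
Fix $T=\{y_1<\dots<y_t\}\subseteq W$ and put $T_j=\{y_1,\dots,y_j\}$. Define
\[
 Q_j=Q\bigl(T_j,\,R\cup(T\setminus T_j)\bigr),\qquad V_j^N=H^{j-N}(Q_j).
\]
Then $Q_0=\F_2$ and $Q_t=Q(T,R)$. The complex $Q_j$ depends only on the edges of $H[T\cup R]$ that meet $T_j$.

Let $y=y_j$, and let $\mathfrak m$ be the span of the generators $[u_y\pm u_z]$ with $z\in R\cup(T\setminus T_j)$. By (A2) we have $\mathfrak m^2Q_j=0$, and there is an exact sequence of complexes
\[
 0\to\mathfrak m\otimes Q_{j-1}\to Q_j\to Q_{j-1}\to0 .
\]
For $r\in R$, the component of the connecting map along $e_{yr}$ is $\Omega_r+h_y(r)$. Here $\Omega_r$ is an endomorphism of each $V_{j-1}^N$ that depends only on the edges of $H[T\cup R]$ meeting $T_{j-1}$. Put
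\[
 K^N(h)=\{v\in V_{j-1}^N:\ \Omega_rv=h(r)v\text{ for all }r\in R\}.
\]
The long exact sequence gives the first inequality below. The second holds because common eigenvectors with distinct systems of eigenvalues are linearly independent.
\begin{equation}\label{eq:rec}
 \dim V_j^N\le2n\dim V_{j-1}^N+\dim K^{N-1}(h_y),\qquad \sum_h\dim K^N(h)\le\dim V_{j-1}^N .
\end{equation}

For any $y\in W$, let $\cG_y\subseteq\cG_y^*$ be generated by $H[W]$ and the $h_{y'}$ with $y'\in W$, $y'<y$. Call $y$ \emph{predictable} if the value taken by $h_y$ has conditional probability larger than $\theta$ given $\cG_y$. Let $m$ be the number of predictable vertices in $W$. By the inequalities of Markov and Jensen, $\E\,m\le\theta^{-1}\sum_yp_y$.

Let $m_j$ be the number of predictable vertices in $T_j$, and consider
\[
 \Phi_j=\sum_N\theta^{\,m_j-N}\dim V_j^N .
\]
The quantities $m_{j-1}$ and $\Phi_{j-1}$ and the spaces $K^N(h)$ are determined by $\cG_{y_j}$. If $y_j$ is predictable, then \eqref{eq:rec} gives $\Phi_j\le(2n+1)\Phi_{j-1}$. Otherwise it gives
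\[
 \Phi_j\le2n\,\Phi_{j-1}+\theta^{-1}\sum_N\theta^{\,m_{j-1}-N}\dim K^N(h_{y_j}).
\]
In this second case each value of $h_{y_j}$ has conditional probability at most $\theta$. So by \eqref{eq:rec}, the last term contributes at most $\Phi_{j-1}$ to $\E(\Phi_j\mid\cG_{y_j})$. It follows that $\E\,\Phi_t\le(2n+2)^t$.

For a set $T$ attaining the defect we have $\Phi_t\ge\theta^{\,m-d(W,R)}$. Summing over all $T\subseteq W$ gives
\[
 \E\,\theta^{\,m-d(W,R)}\le(4n+4)^n ,
\]
and Jensen's inequality completes the proof.
\end{proof}

\subsection{Counting graphs with cohomology in low degree}

Let $\cF_{n,i}$ be the set of graphs on $[n]$ that are isomorphic to an induced subgraph of some finite graph $H^+$ with $\ell(H^+)\le i$. The next proposition says that once $n$ is appreciably larger than $i$, an additional vertex carries very little information.

\begin{proposition}\label{pr:delete}
For $\varepsilon\in(0,1)$, $n\ge n_0(\varepsilon)$ and $i\le(1-\varepsilon)n$, we have $|\cF_{n,i}|\le n2^{\varepsilon n}|\cF_{n-1,i}|$.
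\end{proposition}

\begin{proof}
Suppose not. For $y\in[n]$, divide $\cF_{n,i}$ into \emph{$y$-classes} according to the graph $H-y$. There are at most $n|\cF_{n-1,i}|$ classes in all. Repeatedly discard the members of any class that is non-empty but has fewer than $2^{\varepsilon n}$ members left. Each class is used at most once, so a non-empty family $\cF$ remains, all of whose non-empty classes have at least $2^{\varepsilon n}$ members. Let $H$ be a uniformly random member of $\cF$.

Put $b=\lceil2/\varepsilon\rceil$ and divide $[n]$ into $\lceil8b/\varepsilon\rceil$ cells of nearly equal size. Let $W_1,\dots,W_w$ be all the unions of $b$ cells. Then $w$ depends only on $\varepsilon$, and $|W_j|\le\varepsilon n/4$ for large $n$. Independently of $H$, choose uniformly random disjoint sets $R_1,\dots,R_w\subseteq[n]$ of size $\rho=\lfloor\sqrt n\rfloor$.

We will apply Lemma \ref{le:random} to $(W_j\setminus R_j,R_j)$. The estimate of $p_y$ is a simple case of the principle that random sampling preserves entropy \cite{NZ}. Fix $j$ and $y\in W_j$. Let $H'$ be a uniformly random member of $\cF$ that agrees with $H$ away from $y$ and on the pairs from $y$ to $W_j$. For $y\notin R_j$, Jensen's inequality shows that $p_y$ is at most the probability, given $R_j$, that $H$ and $H'$ agree on the pairs from $y$ to $R_j$.

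Choose $\eta=\eta(\varepsilon)>0$ such that a Hamming ball of radius $\eta n$ in $\F_2^n$ has at most $2^{\varepsilon n/4}$ points. The pairs from $y$ to $W_j$ split each $y$-class into at most $2^{\varepsilon n/4}$ parts. Summing over the parts, the probability that $H$ and $H'$ differ in at most $\eta n$ pairs is at most
\[
 2^{\varepsilon n/4}\cdot2^{\varepsilon n/4}\cdot2^{-\varepsilon n}=2^{-\varepsilon n/2}.
\]
If they differ in more pairs, then $R_j$ misses all the differences with probability at most $(1-\eta)^\rho$. So the average of $p_y\mathbf 1_{y\notin R_j}$ over $R_j$ is at most $2^{-c\sqrt n}$, for some $c=c(\varepsilon)>0$ and all large $n$. Taking $\theta=2^{-c\sqrt n/2}$ in Lemma \ref{le:random} gives
\[
 \E\sum_{j=1}^wd(W_j\setminus R_j,R_j)=O_\varepsilon(\sqrt n\log n).
\]

Fix $H$ and $R_1,\dots,R_w$ for which the sum is at most its mean, and put $R=\bigcup_jR_j$. By definition, $H$ is an induced subgraph of a graph $H^+$ on some $S\supseteq[n]$ with $\ell(H^+)\le i$. Apply Proposition \ref{pr:local} to $H^+$ with the sets $R_j$ and $W_j\setminus R$. A subset of $S\setminus R$ that lies in no $W_j$ either meets $S\setminus[n]$ or has more than $b$ elements. Hence $\nu\le|S|-n+n/b$, and
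\[
 i\ \ge\ \ell(H^+)\ \ge\ n-w\rho-\frac nb-O_\varepsilon(\sqrt n\log n)\ >\ (1-\varepsilon)n
\]
for large $n$. This is a contradiction.
\end{proof}

\begin{theorem}\label{th:count}
For $\varepsilon>0$, $k\ge k_0(\varepsilon)$ and $i\ge1$, at most $2^{(1+\varepsilon)ik/2}$ graphs $H$ on $[k]$ satisfy $\ell(H)\le i$.
\end{theorem}

\begin{proof}
For $i\ge k$ the bound exceeds the number of all graphs. For $i\le k/40$, Lemma \ref{le:crude} leaves at most $k^{6i}2^{18i^2}$ graphs, which is at most $2^{ik/2}$ for large $k$.

Let $k/40<i<k$. Take a small $\varepsilon'>0$ and put $n_1=\lceil i/(1-\varepsilon')\rceil$. Applying Proposition \ref{pr:delete} with $\varepsilon'$ to every $n$ with $n_1<n\le k$, and bounding the number of graphs on at most $n_1$ vertices trivially, we get
\[
 \log|\cF_{k,i}|\le\frac{n_1^2}2+\varepsilon'k^2+k\log k\le\frac{ik}2+O(\varepsilon'k^2+k\log k).
\]
Since $k^2\le40ik$, this is at most $(1+\varepsilon)ik/2$ when $\varepsilon'$ is small and $k$ is large.
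\end{proof}

\section{Lower bounds on Diophantine tuples}\label{se:tuples}

\subsection{Overall strategy}

Let $f(x,y)$ be either $xy+\lambda$, with $\lambda\in\F_q^*$, or $x+y$. Take $C=\{0,1,-1\}$ in the first case and $C=\{0\}$ in the second. Call $x\in\F_q^k$ \emph{admissible} if its entries are distinct and non-zero and $f(x_a,x_b)\ne0$ for all $a,b$, including $a=b$. Let $X_k(\F_q)$ be the set of admissible tuples.

Every admissible $j$-tuple has the same number of admissible extensions, and this number is at least $q-3-2j$. Hence
\begin{equation}\label{eq:adm}
 |X_k(\F_q)|\ge q^k\Bigl(1-\frac{k^2+2k}q\Bigr).
\end{equation}
For $k=O(\log q)$ it therefore makes no difference, in total variation, whether we sample from $X_k(\F_q)$ or from $\F_q^k$.

Let $\chi$ be the quadratic character of $\F_q$. For a graph $H$ on $[k]$, put
\[
 \Sigma(H)=\sum_{x\in X_k(\F_q)}\chi\Bigl(\prod_{ab\in H}f(x_a,x_b)\Bigr).
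\]
Up to normalization, these sums are the Fourier coefficients of the distribution of the pattern of squares. The next proposition allows us to bound them using Theorem \ref{th:count}.

\begin{proposition}\label{pr:deligne}
We have $|\Sigma(H)|\le\sum_i\beta_i(H)\,q^{k-i/2}$.
\end{proposition}

\begin{proof}
See Appendix \ref{se:etale}.
\end{proof}

For $k\ge2$ the arrangement has at most $2k^2$ hyperplanes, so $\beta_i(H)\le(2k^2)^i$. If $4k^2\le\sqrt q$ and $H$ has an edge, then Proposition \ref{pr:deligne} and \eqref{eq:adm} give
\begin{equation}\label{eq:coef}
 \frac{|\Sigma(H)|}{|X_k(\F_q)|}\le2\Bigl(\frac{4k^2}{\sqrt q}\Bigr)^{\ell(H)} .
\end{equation}

\subsection{Patterns of squares}

For a graph $G$ on $[k]$, let $P_k(G)$ be the proportion of $x\in X_k(\F_q)$ such that, for $a\neq b$, the value $f(x_a,x_b)$ is a square exactly when $ab\in G$.

\begin{theorem}\label{th:patterns}
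Let $\delta\in(0,1)$ and let $q\ge q_0(\delta)$ be an odd prime power.
\begin{enumerate}
\item If $k\le(1-\delta)\log q$, then $\bigl|2^{\binom k2}P_k(G)-1\bigr|\le q^{-\delta/3}$ for every graph $G$ on $[k]$.
\item If $k\le(2-\delta)\log q$, then $\sum_G\bigl|P_k(G)-2^{-\binom k2}\bigr|\le q^{-\delta/5}$.
\end{enumerate}
\end{theorem}

\begin{proof}
The distribution $P_j$ is a marginal of $P_k$ for $j<k$. So in each part we may take $k$ as large as allowed, and then Theorem \ref{th:count} applies with $\varepsilon=\delta/20$. Put $\widehat P(H)=\Sigma(H)/|X_k(\F_q)|$. Fourier inversion reads
\[
 2^{\binom k2}P_k(G)=1+\sum_{H\ne\emptyset}(-1)^{|H\setminus G|}\widehat P(H).
\]

For the first part, group the graphs $H$ by the value $i=\ell(H)\ge1$. By \eqref{eq:coef} and Theorem \ref{th:count},
\[
 \sum_{H\ne\emptyset}|\widehat P(H)|\le2\sum_{i\ge1}\Bigl(\frac{4k^2\,2^{(1+\varepsilon)k/2}}{\sqrt q}\Bigr)^i=O\bigl(k^2q^{-(\delta-\varepsilon)/2}\bigr),
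\]
which is at most $q^{-\delta/3}$ for large $q$.

For the second part, the Cauchy--Schwarz inequality and Parseval's identity give
\[
 \Bigl(\sum_G\bigl|P_k(G)-2^{-\binom k2}\bigr|\Bigr)^2\le\sum_{H\ne\emptyset}\widehat P(H)^2\le4\sum_{i\ge1}\Bigl(\frac{16k^4\,2^{(1+\varepsilon)k/2}}q\Bigr)^i=O\bigl(k^4q^{-\delta/2+\varepsilon}\bigr).
\]
This is at most $q^{-2\delta/5}$ for large $q$.
\end{proof}

\subsection{The number of Diophantine tuples}

\begin{theorem}\label{th:tuples}
Let $\delta\in(0,1)$, $q\ge q_0(\delta)$, $\lambda\in\F_q^*$ and $k\le(1-\delta)\log q$. Then
\[
 N_k(q,\lambda)=\bigl(1+O(q^{-\delta/3})\bigr)\frac{q^k}{k!\,2^{\binom k2}} .
\]
In particular $M(q,\lambda)\ge(1-o(1))\log q$, uniformly in $\lambda$.
\end{theorem}

\begin{proof}
Let $n_j$ be the number of admissible ordered $D(\lambda)$-tuples of length $j$. By \eqref{eq:adm} and Theorem \ref{th:patterns}, applied to the complete graph,
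\[
 n_j=\bigl(1+O(q^{-\delta/3})\bigr)q^j2^{-\binom j2}\qquad(j\le k).
\]

It remains to bound the number of ordered $D(\lambda)$-tuples that are not admissible. From such a tuple, delete every entry $x_a$ for which $x_ax_b=-\lambda$ for some $b\le a$. What remains is admissible. Each deleted entry is either a square root of $-\lambda$ or equal to $-\lambda/x_b$ for a remaining entry $x_b$. So the number in question is at most
\[
 \sum_{j\ge1}\bigl(k(k+2)\bigr)^jn_{k-j}\le2q^k2^{-\binom k2}\sum_{j\ge1}\Bigl(\frac{k(k+2)2^k}q\Bigr)^j=O\Bigl(k^2q^{-\delta}\,q^k2^{-\binom k2}\Bigr).
\]
Dividing by $k!$ gives the result.
\end{proof}

\section{Analysis of the ranges obtained}\label{se:sharp}

Neither of the constants $1$ and $2$ in Theorem \ref{th:patterns} can be increased.

\begin{proposition}\label{pr:sharp}
\begin{enumerate}
\item Let $q$ be a sufficiently large square and let $\log q+2\le k\le3\log q$. Then
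\[
 N_k(q,1)\ge2^{k/2-1}\cdot\frac{q^k}{k!\,2^{\binom k2}} .
\]
\item For any $q$ and $k\ge2\log q+2$, at most a proportion $2^{-k/2}$ of the graphs on $[k]$ occur as the pattern of a tuple in $\F_q^k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Every element of the subfield of order $\sqrt q$ is a square in $\F_q$. So any $k$ distinct non-zero elements of this subfield form a Diophantine tuple, and $k!\,N_k(q,1)\ge\frac12q^{k/2}$. Since $2^{\binom k2}\ge q^{k/2}2^{k/2}$, the first claim follows. For the second, there are only $q^k\le2^{\binom k2-k/2}$ tuples.
\end{proof}

The first obstruction comes from a subfield and is absent when $q$ is prime. The random model suggests that $M(p,1)\ge(2-o(1))\log p$ for primes $p$, and we do not prove this. By Proposition \ref{pr:sharp}, a proof of \eqref{eq:model} for $k=(1+\delta)\log p$ would have to distinguish prime fields from fields of square order. Bounds that use only Betti numbers and weights, as ours do, cannot make this distinction.

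\appendix
\section{From the complex to the character sum}\label{se:etale}

We prove Proposition \ref{pr:deligne}. The bound on twisted Betti numbers is the \'etale form of a case of the inequality of Papadima and Suciu \cite{PS}. For the argument through the double cover, see Yoshinaga \cite{Yo}.

Let $X$ be the variety of admissible $k$-tuples, taken over $\overline{\F}_q$. If $f=x+y$, it is the complement of the arrangement \eqref{eq:arr} with $C=\{0\}$ and $u_a=x_a$. If $f=xy+\lambda$, choose $s$ with $s^2=-\lambda$ and put $u_a=(x_a-s)/(x_a+s)$. The values $x_a=s,-s,\infty,0$ correspond to $u_a=0,\infty,1,-1$, and
\[
 x_ax_b+\lambda=\frac{2s^2(u_a+u_b)}{(1-u_a)(1-u_b)} .
\]
So $X$ is the complement of \eqref{eq:arr} with $C=\{0,1,-1\}$.

\begin{lemma}\label{le:OS}
Sending each generator to the Kummer class of its affine form gives an isomorphism $A([k])\simeq H^*(X,\F_2)$. Moreover $\dim H^i(X,\mathbb Q_2)=\dim A^i([k])$.
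\end{lemma}

\begin{proof}
This is standard, and we recall the argument. Each defining relation of $A([k])$ is a product of $m$ Kummer classes pulled back from an affine variety of dimension less than $m$, so it holds in cohomology. For a dependent family with a common point, the classes to use are those of the ratios of the forms.

Forgetting the last coordinate exhibits $X$ as the complement of disjoint sections in a projective line over the variety for $k-1$. With coefficients $\mathbb Z/2^e$, the only higher direct image is the first, and it is free on the Kummer classes of the forms involving $u_k$. By the Leray--Hirsch theorem and induction, $H^*(X,\mathbb Z/2^e)$ is free on the standard monomials for every $e$. Both claims follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:deligne}]
Let $\pi:Y\to X$ be the \'etale double cover $z^2=\prod_{ab\in H}f(x_a,x_b)$. Under Lemma \ref{le:OS}, its class in $H^1(X,\F_2)$ is $\omega_H$. The connecting map of the sequence
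\[
 0\to\F_2\to\pi_*\F_2\to\F_2\to0
\]
is the cup product with this class. Hence
\[
 \dim H^i(Y,\F_2)=\dim\operatorname{coker}(\omega_H:A^{i-1}\to A^i)+\dim\ker(\omega_H:A^i\to A^{i+1})=\dim A^i+\beta_i(H).
\]
On the other hand $\pi_*\mathbb Q_2=\mathbb Q_2\oplus\cL$, where $\cL$ is the Kummer sheaf whose trace function is the summand of $\Sigma(H)$. Since $\dim H^i(Y,\mathbb Q_2)\le\dim H^i(Y,\F_2)$, Lemma \ref{le:OS} yields
\[
 \dim H^i(X,\cL)\le\beta_i(H).
\]

The variety $X$ is smooth of dimension $k$ and $\cL$ is self-dual. By Poincar\'e duality, $H_c^{2k-i}(X,\cL)$ also has dimension at most $\beta_i(H)$. Deligne's theorem \cite[Th\'eor\`eme 3.3.1]{De} states that, for a sheaf of weight $0$, the eigenvalues of Frobenius on $H_c^j$ have absolute value at most $q^{j/2}$. The Grothendieck--Lefschetz trace formula now gives $|\Sigma(H)|\le\sum_i\beta_i(H)\,q^{k-i/2}$.
\end{proof}

\end{document}
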